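# Hypergeometric systems and random partitions with a Jack parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borodin and Olshanski expressed the correlation functions of the z-measures on partitions through the Gauss hypergeometric function and a second order difference operator. We treat the z-measures with a Jack parameter $\theta>0$, their case being $\theta=1$. The Gauss function is replaced by an explicit matrix hypergeometric series, which gives all correlation functions for every rational $\theta$. We then prove, for arbitrary $\theta>0$, that two local limits exist: the limit $\xi\to1$, which deforms the gamma kernel process, and the bulk limit, which deforms the discrete sine process. The bulk limit theorem covers the Jack–Plancherel measure.

## Introduction

**Main definitions and motivations.** The z-measures are probability measures on the set $\mathbb Y$ of partitions. They depend on parameters $z,z',\xi$ and on a Jack parameter $\theta$, introduced by Kerov [Ke], which plays the role of $\beta/2$ in random matrix theory. A random partition $\lambda$ defines the point process
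$$X(\lambda)=\{\lambda_i-\theta(i-1):i\ge1\}\subset\mathbb R .$$

For $\theta=1$, the main theorem of [BO1], first obtained in another form in [BO2], computes all correlation functions of $X(\lambda)$ as minors of the discrete hypergeometric kernel. Such formulas lead to the gamma kernel as $\xi\to1$ [BO3] and, for the Plancherel measure, to the discrete sine kernel in the bulk [BOO], [Jo].

Much less is known for other $\theta$. Strahov [St] found Pfaffian formulas for $\theta=2$, which is dual to $\theta=\frac12$. For integer $\theta$, the paper [BO4] relates lattice correlation functions to averages of characteristic polynomials and computes their continuous scaling limit. For general discrete $\beta$-ensembles, global fluctuations [BGG], [BoGG] and, when $\beta\ge1$, rigidity and edge universality [GH] are known. To the best of our knowledge, neither the lattice correlation functions nor the existence of the two local limits has been established outside $\theta=\frac12,1,2$.

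**The results.**

(1) For every $\theta>0$, the average of a product of $m$ "characteristic polynomials" of $\lambda$ is a hypergeometric series built from two explicit triangular matrices of size $2^m$ (Theorem 3.1). It satisfies difference equations that generalize the one in [BO1].

(2) For every rational $\theta$, each correlation function is a derivative of this series (Theorem 3.2).

(3) For every $\theta>0$, the process $X(\lambda)$ converges as $\xi\to1$ (Theorem 4.1). For irrational $\theta$ we assume $z\notin\mathbb R$.

(4) For every $\theta>0$, the z-measures and the Jack–Plancherel measure have a local limit in the bulk. It depends only on $\theta$ and the local density (Theorem 5.1).

We do not obtain a formula as in (2) for irrational $\theta$, or closed formulas for the limit processes.

**The method.** In place of analytic continuation from the Meixner ensemble we use Nekrasov's equations [Ne1], [BGG]. A partition has two characteristic polynomials, one for its rows and one for its columns. On their products the equations close into a finite linear system.

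Several ingredients have predecessors. Differential and difference equations are derived from Nekrasov's equations in [Ne2], [JLN]. Finite systems for continuous $\beta$-ensembles appear in [FR], [DL]. For rational $\theta$, our proof of (4) has the same plan as Bourgade and Huang's characterization of the continuous process $\mathrm{Sine}_\beta$ for rational $\beta$ [BH]: a local law, a linear system, and the selection of a solution at infinity. The derivation of a local law from high moments of loop equations follows [BMP]. Irrational $\theta$ requires a further argument, in which we tilt the measure and then show that the tilt is negligible.

**Organization of the paper.** Section 1 contains definitions and Nekrasov's equations, and section 2 derives the linear system. The exact formulas are in section 3, and the limit $\xi\to1$ is in section 4. Sections 5–7 treat the bulk.

## 1. Z-measures with a Jack parameter

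Put $\varepsilon=1-\theta$ and $\Lambda=\mathbb Z+\theta\mathbb Z$. The *content* of the box $\square=(i,j)$ is $c(\square)=j-1-\theta(i-1)$. Let $H(\lambda)$ and $H'(\lambda)$ be the products, over the boxes of $\lambda$, of $\mathrm{arm}+\theta\,\mathrm{leg}+1$ and of $\mathrm{arm}+\theta\,\mathrm{leg}+\theta$.

**Definition 1.1.** For a polynomial $r(x)=\xi x^2+r_1x+r_0$ set
$$\mu(\lambda)=\frac{\prod_{\square\in\lambda}r(c(\square))}{H(\lambda)H'(\lambda)},\qquad \langle f\rangle_n=\sum_{|\lambda|=n}\mu(\lambda)f(\lambda),\qquad \mathbb Ef=\frac1{\mathcal N}\sum_{n\ge0}\langle f\rangle_n,$$
where $\mathcal N=\sum_n\langle1\rangle_n$.

- The *z-measure* has $r(x)=\xi(z+x)(z'+x)$ with $0<\xi<1$. We assume that $z,z'$ are real or complex conjugate, that $zz'>0$, and that $\mu\ge0$.
- The poissonized *Jack–Plancherel measure* has $r\equiv\tau>0$.

The sums $\langle1\rangle_n$ equal $\xi^n(zz'/\theta)_n/n!$ and $(\tau/\theta)^n/n!$, respectively. See [Ke], or take $m=0$ in (2.3) below. Thus $\mathcal N=(1-\xi)^{-zz'/\theta}$ or $\mathcal N=e^{\tau/\theta}$.

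A *type* is a number $a\in\{1,-\theta\}$. We write $b=\varepsilon-a$ for the other type and $s=\operatorname{sgn}a$. Note that $ab=-\theta$. Put
$$X_1=X(\lambda),\qquad X_{-\theta}=\{j-1-\theta\lambda'_j:j\ge1\}.$$
The *row rods* $[x-\theta,x]$, $x\in X_1$, and the *column rods* $[x,x+1]$, $x\in X_{-\theta}$, tile $\mathbb R$. Indeed, this holds for $\lambda=\varnothing$, and adding a box interchanges two adjacent rods.

The *characteristic polynomials* of $\lambda$ are the real entire functions
$$\chi_1(u)=\frac{\theta^{-u/\theta}}{\Gamma(u/\theta)}\prod_{\square\in\lambda}\Big(1+\frac1{c(\square)-u}\Big),\qquad \chi_{-\theta}(u)=\frac1{\Gamma(-u)}\prod_{\square\in\lambda}\Big(1-\frac\theta{c(\square)-u}\Big).\tag{1.1}$$
Telescoping shows that the zeros of $\chi_a$ are simple and form the set $X_a$. By the Weierstrass product for $1/\Gamma$, we have $(\log\chi_a)''=-\sum_{x\in X_a}(u-x)^{-2}$, and $|\chi_a(u)|$ increases with $|\operatorname{Im}u|$. Directly from (1.1),
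$$\chi_a(u-b)=\frac{s\,\chi_a(u)}{Y(u)},\qquad Y(u):=u\prod_{\square\in\lambda}\Big(1-\frac\theta{(u-c(\square))(u-c(\square)-\varepsilon)}\Big).\tag{1.2}$$
In particular $Y(u)=u-\theta|\lambda|/u+O(u^{-2})$. With $\ell_i=\lambda_i-\theta(i-1)$ and $N>|\lambda|$,
$$Y(u)=(u+\theta N)\prod_{i=1}^N\frac{u-\ell_i}{u-\ell_i+\theta}.\tag{1.3}$$
So for $\operatorname{Im}u>0$, the argument of $Y(u)$ is the total angle under which the row rods are seen from $u$. It lies in $(0,\pi)$. The Schwarz–Pick lemma then gives, in the upper half-plane,
$$\Big|\frac{Y'(u)}{Y(u)}\Big|\le\frac1{\operatorname{Im}u},\qquad\Big|\frac{Y(u)}{Y(v)}\Big|\le\frac{|u-\bar v|^2}{\operatorname{Im}u\,\operatorname{Im}v}.\tag{1.4}$$

Let $\psi$ be a rational function without real poles, with $\psi(\infty)=1$. We call $f(\lambda)=\mathrm{const}\cdot\prod_\square\psi(c(\square))$ *multiplicative with symbol* $\psi$. A bounded interval contains the contents of only $O(\sqrt{|\lambda|})$ boxes. Hence $|f(\lambda)|\le e^{o(|\lambda|)}$, which justifies all summations over $n$ below. The same bound holds for $\chi_a(u)$, locally uniformly in $u\in\mathbb C$.

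The following is a form of Nekrasov's equation. We set $\langle\,\cdot\,\rangle_{-1}=0$.

**Proposition 1.2.** *If $f$ is multiplicative with symbol $\psi$, then the rational function*
$$W_n(x)=\langle f\,Y(x+\varepsilon)\rangle_n+r(x)\psi(x)\langle f/Y(x)\rangle_{n-1}$$
*has no real poles.*

*Proof.* By (1.3), the poles of $1/Y(x)$ are simple and lie at the contents of the addable boxes. Those of $Y(x+\varepsilon)$ are simple and lie at the contents of the removable boxes. Grouping the boxes of each row by leg length gives, with $\ell_{ij}=\ell_i-\ell_j$,
$$\frac1{HH'}=\prod_{i<j\le N}\frac{\Gamma(\ell_{ij}+1)\Gamma(\ell_{ij}+\theta)}{\Gamma(\ell_{ij})\Gamma(\ell_{ij}+\varepsilon)}\prod_{i\le N}\frac{\Gamma(\theta)}{\Gamma(\ell_i+\theta N)\Gamma(\ell_i+\theta N+\varepsilon)}.$$
Let $\nu$ be obtained from $\lambda$ by adding a box of content $c=\ell_k$, and take $N>|\nu|$. The last formula and (1.3) give
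$$\frac{HH'(\lambda)}{HH'(\nu)}=\frac1{(c+\theta N)(c+\theta N+\varepsilon)}\prod_{j\ne k}\frac{(\ell_{kj}+1)(\ell_{kj}+\theta)}{\ell_{kj}(\ell_{kj}+\varepsilon)}=-\frac{\operatorname{Res}_{x=c}1/Y_\lambda(x)}{\operatorname{Res}_{x=c}Y_\nu(x+\varepsilon)}.\tag{1.5}$$
Therefore the residues of $W_n$ cancel in pairs. ∎

Put $T(x)=(1+\xi)x+\varepsilon+r_1$. Suppose that $\psi=1+O(x^{-2})$. Expanding $W_n$ in partial fractions and summing over $n$, we get for nonreal $x$
$$\mathbb E\Big[f\Big(Y(x+\varepsilon)+\frac{r(x)\psi(x)}{Y(x)}\Big)\Big]=T(x)\,\mathbb Ef+\sum\operatorname{Res}_\zeta\frac{r(\zeta)\psi(\zeta)\,\mathbb E[f/Y(\zeta)]}{x-\zeta},\tag{1.6}$$
where the sum runs over the poles of $\psi$.

## 2. A hypergeometric system

Fix types $a_k$, $k\in I=\{1,\dots,m\}$, with the corresponding $b_k,s_k$. Call $u\in\mathbb C^m$ *generic* if all $u_k$ are nonreal and $u_j-u_k\notin\Lambda$ for $j\ne k$. Let $u^{k\pm}$ be $u$ with $u_k$ replaced by $u_k\pm b_k$. For $J\subset I$ set
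$$f_J(u)=\prod_{k\in I}\chi_{a_k}(u_k)\prod_{k\in J}\frac1{Y(u_k)},\qquad F_J(u)=\mathbb Ef_J(u).$$
We regard $f=(f_J)$ and $F=(F_J)$ as vectors of length $2^m$. By (1.2) they are entire in $u$, and
$$F_{J\cup k}(u)=s_kF_J(u^{k-})\qquad(k\notin J).\tag{2.1}$$

Write $a(J)=\sum_{k\in J}a_k$, and let $e(J)$ be the sum of $a_ja_k$ over the pairs $j<k$ in $J$. Put
$$\alpha_{kJ}=\prod_{j\in J\setminus k}\Big(1-\frac{a_j}{u_k-u_j}\Big),\qquad\beta_{kJ}=\prod_{j\in J^c\setminus k}\Big(1+\frac{a_j}{u_k-u_j}\Big).$$
Let $A$ and $B$ be the triangular matrices whose only nonzero entries are
$$\begin{aligned}A_{JJ}&=e(J)-\sum_{k\in J}a_ku_k,& A_{J,J\setminus k}&=a_k\alpha_{kJ}\quad(k\in J),\\ B_{JJ}&=r_0+r_1a(J^c)+\xi\Big(e(J^c)+\sum_{k\notin J}a_ku_k\Big),& B_{J,J\cup k}&=-a_kr(u_k)\beta_{kJ}\quad(k\notin J).\end{aligned}\tag{2.2}$$

**Proposition 2.1.** *For generic $u$,*
$$(\theta n-A)\langle f\rangle_n=(\xi\theta(n-1)+B)\langle f\rangle_{n-1}.\tag{2.3}$$
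*Moreover, for $k\notin J$,*
$$\begin{aligned}s_k\prod_{j\in J}\Big(1-\frac{a_j}{u_k+b_k-u_j}\Big)F_J(u^{k+})&+s_kr(u_k)\beta_{kJ}F_J(u^{k-})\\=t_{kJ}F_J(u)&+\sum_{j\notin J\cup k}\frac{a_jr(u_j)\beta_{jJ}F_{J\cup j}(u)}{u_k-a_k-u_j}-\sum_{j\in J}\frac{a_j\alpha_{jJ}F_{J\setminus j}(u)}{u_k+b_k-u_j},\end{aligned}\tag{2.4}$$
*where $t_{kJ}=T(u_k-a_k)-a(J)+\xi a(J^c)$.*

*Proof.* The symbol of $f_J$ is $\tilde\kappa/\kappa$, where
$$\kappa(x)=\prod_{j\in J}\Big(1-\frac{a_j}{x+\varepsilon-u_j}\Big),\qquad\tilde\kappa(x)=\prod_{j\notin J}\Big(1+\frac{a_j}{x-u_j}\Big).$$
By Proposition 1.2, the only poles of $\kappa W_n$ are those of $\kappa$ and $\tilde\kappa$. Hence
$$\begin{aligned}\kappa(x)\langle f_JY(x+\varepsilon)\rangle_n&+r(x)\tilde\kappa(x)\langle f_J/Y(x)\rangle_{n-1}\\={}&(x+\varepsilon-a(J))\langle f_J\rangle_n+(\xi x+r_1+\xi a(J^c))\langle f_J\rangle_{n-1}\\&+\sum_{j\notin J}\frac{a_jr(u_j)\beta_{jJ}\langle f_{J\cup j}\rangle_{n-1}}{x-u_j}-\sum_{j\in J}\frac{a_j\alpha_{jJ}\langle f_{J\setminus j}\rangle_n}{x+\varepsilon-u_j}.\end{aligned}\tag{2.5}$$
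Since $Y(x)=x-\theta|\lambda|/x+O(x^{-2})$, the coefficient of $1/x$ at infinity on the left is
$$(A_{JJ}-\theta n)\langle f_J\rangle_n+(B_{JJ}+\xi\theta(n-1))\langle f_J\rangle_{n-1}.$$
Comparing it with the right side proves (2.3). To get (2.4), sum (2.5) over $n$, put $x=u_k-a_k$, which is a zero of $\tilde\kappa$, and use (1.2). ∎

**Remark 2.2.** For $\theta=m=a_1=1$, equation (2.4) reads
$$F_\varnothing(u-1)+\xi(z+u)(z'+u)F_\varnothing(u+1)=\big(u-1+\xi(z+z'+u)\big)F_\varnothing(u).$$
With $u=x+\frac12$, and up to a gauge factor, this is the equation for the eigenfunction $\psi_{-1/2}$ in [BO1, Proposition 2.1].

## 3. The correlation functions

**Theorem 3.1.** *For every $\theta>0$ and every measure of Definition 1.1,*
$$F(u)=\frac1{\mathcal N}\sum_{n\ge0}G_nG_{n-1}\cdots G_1\,f^0,\qquad G_n=(\theta n-A)^{-1}(\xi\theta(n-1)+B),\tag{3.1}$$
*where*
$$f^0_J=\prod_{k:\,a_k=1}\frac{\theta^{-u_k/\theta}}{\Gamma(u_k/\theta)}\prod_{k:\,a_k=-\theta}\frac1{\Gamma(-u_k)}\prod_{k\in J}\frac1{u_k}.$$
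*Each term of the series extends to an entire function of $u$, and the series converges locally uniformly on $\mathbb C^m$.*

*Proof.* The diagonal entries of the triangular matrix $\theta n-A$ do not vanish identically. So (2.3) identifies the $n$th term with $\langle f\rangle_n$, which is entire. Convergence follows from the bound $e^{o(|\lambda|)}$. ∎

To pass to correlation functions we use products whose symbols telescope. Define the *staircase* sequence by $t_1=0$ and $t_{k+1}=t_k+a_k$, where $a_k=1$ if $t_k\le0$ and $a_k=-\theta$ otherwise. This is an orbit of the rotation by $1$ of the circle $\mathbb R/(1+\theta)\mathbb Z$, identified with $(-\theta,1]$. For nonreal $v$, the product
$$Z_l(v)=\prod_{k=1}^l\chi_{a_k}(v-t_k)\quad\text{has symbol}\quad\frac{x-v+\delta}{x-v},\qquad\delta=t_{l+1}=a_1+\dots+a_l.\tag{3.2}$$

**Theorem 3.2.** *Let $\theta=p/q$ in lowest terms, and let $x_1,\dots,x_n\in\Lambda=q^{-1}\mathbb Z$. Form the series (3.1) in the variables $u_{ik}$, $i\le n$, $k\le p+q$, where $u_{ik}$ has the staircase type $a_k$. Then*
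$$\operatorname{Prob}\{x_1,\dots,x_n\in X(\lambda)\}=\frac{(-1)^{q(x_1+\dots+x_n)}}{(\pi qC_\theta)^n}\,\frac{\partial^nF_\varnothing}{\partial u_{11}\cdots\partial u_{n1}}\bigg|_{u_{ik}=x_i-t_k},\tag{3.3}$$
*where $C_\theta=2\theta^{-p/2}(2\pi)^{-(p+q)/2}$.*

*Proof.* The staircase has period $p+q$ and visits each point of $\Lambda\cap(-\theta,1]$ once per period. By (3.2), $Z_{p+q}(v)$ does not depend on $\lambda$. Evaluating it at $\lambda=\varnothing$ by the multiplication and reflection formulas for $\Gamma$, we get
$$Z_{p+q}(v)=\prod_{j=0}^{p-1}\chi_1\Big(v+\frac jq\Big)\prod_{j=1}^q\chi_{-\theta}\Big(v-\frac jq\Big)=C_\theta\sin\pi qv.\tag{3.4}$$
At $v=x\in\Lambda$ exactly one factor vanishes, and it is $\chi_1(v)$ precisely when $x\in X(\lambda)$. Thus
$$\chi_1'(x)\prod_{k=2}^{p+q}\chi_{a_k}(x-t_k)=(-1)^{qx}\pi qC_\theta\,\mathbf 1_{x\in X(\lambda)}.$$
Multiply these identities for $x_1,\dots,x_n$ and take the expectation. ∎

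**Remark 3.3.** The size of the matrices in (3.3) depends only on $n$ and $\theta$. For $\theta=1$ the formula computes the same functions as [BO1, Theorems 3.1–3.2], although it does not display their determinantal form. In that case the passage from characteristic polynomials to correlation functions goes back to [BOS].

## 4. The limit $\xi\to1$

The subsets of $\mathbb R$ whose gaps are at least $\theta$ form a compact space $\mathfrak X$ in the vague topology. Convergence of point processes means weak convergence on $\mathfrak X$.

**Theorem 4.1.** *Fix $\theta,z,z'$, with $z\notin\mathbb R$ if $\theta$ is irrational. Under the z-measure, $X(\lambda)$ converges as $\xi\to1$. Under the z-measure conditioned on $|\lambda|=n$, it converges to the same limit as $n\to\infty$.*

For continuous $g=1+O(x^{-2})$ put $\Pi_g(X)=\prod_{x\in X}g(x)$. This is a continuous function on $\mathfrak X$. It depends continuously on $g$, uniformly in $X$, when $g-1$ is measured by $\sup(1+x^2)|g-1|$. By (1.1),
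$$\Pi_g(X_a)=\prod_j\frac{\chi_a(u_j)}{\chi_a(v_j)}\quad\text{if}\quad g(x)=\prod_j\frac{x-u_j}{x-v_j},\quad\sum u_j=\sum v_j,\quad v_j\notin\mathbb R.\tag{4.1}$$
For nonreal $v$, let $\mathcal G_l(v)$ consist of the functions $g$ in (4.1) that are positive on $\mathbb R$ and for which the $v_j$ are the points $v-t_k$ and $\bar v-t_k$ with $k\le l$, $a_k=1$. These sets increase with $l$.

**Lemma 4.2.** *The averages of $\Pi_g$, $g\in\bigcup_l\mathcal G_l(v)$, determine a probability measure on $\mathfrak X$. Consequently, their convergence implies weak convergence.*

*Proof.* If we disregard positivity, $|x-v|^2(g-1)$ ranges over the span of $1$ and the partial fractions with poles at the remaining $v_j$, counted with multiplicity. Suppose that a measure on $\mathbb R\cup\infty$ annihilates this span for all $l$. Its Cauchy transform then has infinitely many zeros, counted with multiplicity, in a compact subset of each half-plane. So the measure vanishes, and the span is dense in $C(\mathbb R\cup\infty)$.

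Taking real parts, we can approximate $1+h$ by elements of $\bigcup_l\mathcal G_l(v)$ for every continuous $h\ge0$ with compact support. The averages of $\Pi_{1+h}$ determine the measure. The last claim follows from the compactness of $\mathfrak X$. ∎

Write $B=\xi B^\circ$ and $S(\xi,u)=\sum_n\langle f\rangle_n$. The matrix $B^\circ$ does not depend on $\xi$, and (2.3) gives
$$\theta\xi(1-\xi)\,\partial_\xi S=(A+\xi B^\circ)S.\tag{4.2}$$
The point $\xi=1$ is a regular singularity. Near it, $S$ is a finite sum of terms $(1-\xi)^{-\nu}\log^j(1-\xi)$ multiplied by convergent power series in $1-\xi$. Call $\nu$ a *leading exponent* if $(1-\xi)^{-\nu}$ occurs in the full expansion while $(1-\xi)^{-\nu-1},(1-\xi)^{-\nu-2},\dots$ do not.

**Lemma 4.3.** *Let $u$ be generic, with $z+u_k,\ z'+u_k\notin\Lambda$ for all $k$. Every leading exponent satisfies $\theta\nu=(z+a(K))(z'+a(K^c))$ for some $K\subset I$.*

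*Proof.* Put $M_m(z,z';u)=A+B^\circ$. By (4.2), the coefficient of $(1-\xi)^{-\nu}$ with the highest power of the logarithm is an eigenvector of $M_m$ with eigenvalue $\theta\nu$.

By (2.1) and (2.4), $S(\xi,u^{k+})$ is obtained from $S(\xi,u)$ by a matrix polynomial in $\xi$. This matrix is invertible at $\xi=1$, because both coefficients on the left of (2.4) are nonzero. So $\nu$ is a leading exponent at every point of $u+\prod_kb_k\mathbb Z$. The rational function $\det(\theta\nu-M_m)$ of $u$ therefore vanishes identically.

We show by induction on $m$, for arbitrary complex $z,z'$, that this forces the stated form of $\nu$. For $m=0$ we have $M_0=zz'$. For $m\ge1$ specialize $u_m=-z$. Then $r(u_m)=0$, and $M_m$ becomes block triangular. By (2.2):

- The block indexed by the sets $J\not\ni m$ is $M_{m-1}(z+a_m,z';u_1,\dots,u_{m-1})$.
- The block indexed by the sets $J\ni m$ is conjugate to $M_{m-1}(z,z'+a_m;u_1-a_m,\dots,u_{m-1}-a_m)$. The conjugating matrix is diagonal, with entries $\prod_{k\in J\setminus m}(u_k+z-a_m)/(u_k+z)$.

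One of the two block determinants vanishes identically, and the induction hypothesis applies to it. ∎

Call $l$ *good* if $\theta=p/q$ and $p+q$ divides $l$, or if $\theta$ is irrational and $l$ is the denominator of a continued fraction convergent of $1/(1+\theta)$. In the first case $\delta=0$. In the second, $\delta\to0$ as $l\to\infty$.

*Proof of Theorem 4.1.* Let $l\ge2$ be good. Put $v=i$ for rational $\theta$ and $v=\delta-z$ otherwise. Let $I$ index the $2l$ factors of $Z_l(v)Z_l(\bar v)$, so that $a(I)=2\delta$. Take $u$ whose coordinates of each type have the same sum as the arguments of the factors of that type. By (4.1),
$$h=\frac{f_\varnothing(u)}{Z_l(v)Z_l(\bar v)}=\Pi_g(X_1)\,\Pi_{g'}(X_{-\theta})$$
for suitable $g,g'$. In particular $h$ is bounded on $\mathbb Y$.

It suffices to show that $\mathbb Eh$ converges when $u$ satisfies the hypotheses of Lemma 4.3 for the parameters $z-\delta,z'-\delta$. Indeed, such $u$ are dense among those allowed, so we can approximate the case $g'=1$, $g\in\mathcal G_l(v)$, uniformly on $\mathbb Y$. In the irrational case a fixed $g\in\mathcal G_{l_0}(-z)$ is in turn approximated by $g(\cdot-\delta)\in\mathcal G_l(v)$. Then Lemma 4.2 applies.

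By (3.2), division by $Z_l(v)Z_l(\bar v)$ changes the parameters in $\mu$ to $z-\delta,z'-\delta$. With $S$ formed from these parameters,
$$\mathbb Eh=\mathrm{const}\cdot(1-\xi)^{zz'/\theta}S_\varnothing(\xi,u),\tag{4.3}$$
where the constant does not depend on $\xi$. By Lemma 4.3, the powers of $1-\xi$ in the expansion of (4.3) have exponents
$$\gamma(\gamma+z-z')/\theta+j,\qquad\gamma=a(K)-\delta\in\mathbb R,\quad j=0,1,\dots.$$
If $z-z'$ is real, these exponents are real. If $z-z'$ is imaginary, their real parts are positive unless $\gamma=j=0$. In either case, boundedness of $\mathbb Eh$ leaves only a constant and terms that tend to zero. So $\mathbb Eh$ has a limit $h_\infty$.

By (4.2), $\mathbb Eh$ continues analytically to $\mathbb C\setminus[1,\infty)$, and the expansion shows that it tends to $h_\infty$ as $\xi\to1$ in this domain. The transfer theorem [FO] says that a function analytic there and equal to $(h_\infty+o(1))(1-\xi)^{-t}$ near $1$, with $t>0$, has Taylor coefficients $(h_\infty+o(1))(t)_n/n!$. Applied to $\sum_n\langle h\rangle_n$ with $t=zz'/\theta$, it gives $\langle h\rangle_n/\langle1\rangle_n\to h_\infty$. ∎

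## 5. Limit points in the bulk

Fix $\theta>0$ and $0<\varphi<\pi$. All constants below may depend on them. Consider a sequence of measures from Definition 1.1, indexed by $N$, and real points $x_N$ such that
$$L^2:=r(x_N)\to\infty,\qquad r'(x_N)/L^2\to0,\qquad T(x_N)/L\to2\cos\varphi.\tag{5.1}$$
For rational $\theta$ we require $x_N\in\Lambda$. For the Jack–Plancherel measure, (5.1) means that $\tau\to\infty$ and $x_N/\sqrt\tau\to2\cos\varphi$.

**Theorem 5.1.** *The process $X(\lambda)-x_N$ converges to a point process that depends only on $\theta$ and $\varphi$.*

The proof occupies sections 5–7. Put
$$y(u)=Y(x_N+u)/L,\qquad\mathcal X_a(u)=\mathrm{const}\cdot L^{-u/b}\chi_a(x_N+u),\qquad M(u)=|y(u)|+|y(u)|^{-1}.$$
The positive random constant is chosen so that $|\mathcal X_a(i)|=1$. We still have $\mathcal X_a(u-b)=s\mathcal X_a(u)/y(u)$. From now on $f_J$ and $Z_l$ are formed from $\mathcal X_a$ and $y$, and symbols are written in the shifted variable.

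Call a finite product of ratios $\mathcal X_a(u)/\mathcal X_a(v)$ with nonreal arguments *balanced*. Examples are $y(u)^{\pm1}$. A balanced $f$ is multiplicative with symbol $\psi=1+O(x^{-2})$. So (1.6) becomes
$$\mathbb E\Big[f\Big(y(x+\varepsilon)+\frac{\rho(x)\psi(x)}{y(x)}\Big)\Big]=t(x)\,\mathbb Ef+\sum\operatorname{Res}_\zeta\frac{\rho(\zeta)\psi(\zeta)\,\mathbb E[f/y(\zeta)]}{x-\zeta},\tag{5.2}$$
summed over the poles of $\rho\psi$. Here $\rho(x)=r(x_N+x)/L^2\to1$ and $t(x)=T(x_N+x)/L\to2\cos\varphi$, locally uniformly.

Set $\omega_1=-\varphi/\theta$ and $\omega_{-\theta}=\varphi-\pi$. Both numbers are negative, and $|b\,\omega_a|<\pi$. In the upper half-plane we take $0\le\operatorname{Im}\log y\le\pi$. Estimates in the lower half-plane follow by conjugation.

**Lemma 5.2.** *For $\eta=\operatorname{Im}u>0$, uniformly in $\lambda$ and $N$,*
$$(\log\mathcal X_a)'(u)=i\omega_a+b^{-1}(\log y(u)-i\varphi)+O(\eta^{-1}+\eta^{-2}).\tag{5.3}$$
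*On compact subsets of $\mathbb C\setminus\mathbb R$ we have $|\mathcal X_a|^{\pm1}\le CM(i)^C$. On each vertical strip of finite width,*
$$|\mathcal X_a(u)|\le CM(i)^C(1+|u|)^Ce^{\pi|\operatorname{Im}u/b|}.\tag{5.4}$$

*Proof.* The zeros of $\mathcal X_a$ are $|b|$-separated, so $(\log\mathcal X_a)''=O(\eta^{-1}+\eta^{-2})$. The integral of $(\log\mathcal X_a)'$ from $u-b$ to $u$ equals $\log y(u)$ for $a=1$ and $\log y(u)-i\pi$ for $a=-\theta$. These are the correct branches, since the imaginary part of the integral is $s$ times the total angle of the rods of type $a$. This proves (5.3).

Now integrate (5.3) from $i$, first horizontally, using (1.4), and then vertically, using $0\le\arg y\le\pi$. For $|\operatorname{Im}u|\le1$ in (5.4), use the monotonicity of $|\mathcal X_a|$ in $|\operatorname{Im}u|$. ∎

We will use the following consequence of (5.2) several times. Let $\eta=\operatorname{Im}u$ be large, and let $f$ be a Laurent monomial in $y(u)$, $y(u+\varepsilon)$ and their conjugates. By (1.2), $\psi-1=O(\eta^{-2})$ outside the discs of radius $\eta/8$ about $u$ and $\bar u$. Let $x=u$ or $0<|\operatorname{Im}x|\le\eta/4$, and suppose that $\rho$ is bounded on the discs and at $x$. Express the residues inside the discs through integrals of $\rho(\psi-1)\mathbb E[f/y]/(x-\zeta)$ over the boundary circles. By (1.4) we obtain
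$$\mathbb E\Big[f\Big(y(x+\varepsilon)+\frac{\rho(x)}{y(x)}-t(x)\Big)\Big]=\Sigma+O(\eta^{-2})\,\mathbb E\big[|f|(M(u)+M(x))\big].\tag{5.5}$$
Here $\Sigma$ is the contribution of the poles of $\rho$ to (5.2), which is zero until section 7. The implied constant depends on the exponents in $f$ and on the bound for $\rho$.

**Lemma 5.3.** *For each $k$ there are $C_k,\eta_k$ such that $\limsup_N\mathbb EM(u)^{2k}\le C_k$ whenever $\operatorname{Im}u\ge\eta_k$.*

*Proof.* Put $V=y(u)+1/y(u)$, so that $|V|\le M(u)\le|V|+2$. Apply (5.5) with $x=u$ to each monomial of $\bar V|V|^{2k-2}$. By (1.4), $y(u+\varepsilon)-y(u)=O(M(u)/\eta)$. Hence, for large $N$,
$$\mathbb E|V|^{2k}\le2\,\mathbb E|V|^{2k-1}+C'_k\eta^{-1}\,\mathbb E(|V|+2)^{2k}.$$
All these moments are finite, so the claim follows for large $\eta$. ∎

By (1.4), all moments of $M(i)$ are bounded in $N$. By Lemma 5.2, the pairs $(\mathcal X_1,\mathcal X_{-\theta})$ are tight as random entire functions, and balanced products are uniformly integrable.

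*From now on $\mathbb E$ refers to an arbitrary subsequential limit.* The deterministic estimates and the moment bounds persist in the limit, and (5.2) holds with $\rho=1$ and $t=2\cos\varphi$. By Lemma 4.2, Theorem 5.1 will follow once we show that $\mathbb E\Pi_g$, for $g\in\bigcup_l\mathcal G_l(i)$, depends only on $g,\theta,\varphi$. Here $\Pi_g$ stands for the balanced product in (4.1).

**Lemma 5.4.** (i) *For large $\eta=\operatorname{Im}u$,*
$$\|\log y(u)-i\varphi\|_{L^2}+\|y(u)^{\pm1}-e^{\pm i\varphi}\|_{L^2}\le C/\eta.\tag{5.6}$$
(ii) *For balanced $f$, the rational function (5.2) equals $2\cos\varphi\,\mathbb Ef+O(x^{-2})$ as $x\to\infty$.*

*Proof.* Put $w(x)=y(x+\varepsilon)+1/y(x)-2\cos\varphi$. Applying (5.5) to the monomials of $\overline{w(u)}$ gives
$$\mathbb E\big[\overline{w(u)}\,w(x)\big]=O(\eta^{-2})\qquad\text{for }x=u\text{ and for }\mathrm{const}\le\operatorname{Im}x\le\eta/4.\tag{5.7}$$
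Taking $x=u$, we get $\|y+1/y-2\cos\varphi\|_{L^2}\le C/\eta$. For nonzero $y$ in the closed upper half-plane,
$$|\log y-i\varphi|+|y^{\pm1}-e^{\pm i\varphi}|\le C\,|y+1/y-2\cos\varphi|.$$
This proves (i).

Let $\Phi$ be the coefficient of $1/x$ in (5.2), and put $\zeta_j=i4^jw(i4^j)$. Then $\mathbb E[f\zeta_j]\to\Phi$. By (5.7), $|\mathbb E\zeta_j\bar\zeta_k|\le C4^{-|j-k|}$ for large $j,k$. So the Cesàro means of the $\zeta_j$ tend to zero in $L^2$, and $\Phi=0$. ∎

## 6. Uniqueness for rational $\theta$

For the moment let $\theta$ and the types $a_1,\dots,a_m$ be arbitrary. An entire vector function $F=(F_J)$ is called a *bulk solution* if it has the following three properties.

- It satisfies (2.1) and (2.4) with $r\equiv1$ and $t_{kJ}=2\cos\varphi$.
- It satisfies
$$\sum_{k\notin J}a_k\beta_{kJ}F_{J\cup k}-\sum_{k\in J}a_k\alpha_{kJ}F_{J\setminus k}=\big(a(J^c)-a(J)\big)\cos\varphi\;F_J.\tag{6.1}$$
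- For bounded $\operatorname{Re}u$,
$$|F(u)|\le C(1+|u|)^C\exp\Big(\pi\sum_k|\operatorname{Im}u_k/b_k|\Big).\tag{6.2}$$

Call $\sigma\in\{\pm1\}^m$ *neutral* if $\sum\sigma_ka_k=0$. With principal branches, put
$$E_\sigma(u)=\exp\Big(i\sum_k\sigma_k\omega_{a_k}u_k\Big),\qquad P_\sigma(u)=\prod_{j<k,\ \sigma_j\ne\sigma_k}(u_j-u_k)^{-a_ja_k/\theta}.$$
For neutral $\sigma$, all the $P_\sigma$ are homogeneous of the same degree $-a(I)^2/4\theta$.

**Proposition 6.1.** *There is an injective linear map $F\mapsto(c_\sigma)$ from bulk solutions to families of constants indexed by neutral $\sigma$, with the following property. Let $v$ have distinct nonreal coordinates with $\operatorname{Re}v_1\ge\dots\ge\operatorname{Re}v_m$, and let $\sigma=\operatorname{sgn}\operatorname{Im}v$ be neutral. Then*
$$\frac{F_\varnothing(tv)}{E_\sigma(tv)P_\sigma(tv)}\to c_\sigma\qquad(t\to+\infty).$$

*Proof.* *Step 1: the equations at large separation.* Put $d=\min_{j\ne k}|u_j-u_k|$ and $y_k=e^{i\sigma_k\varphi}$. The vectors $\mathbf e^\sigma$ with entries $\mathbf e^\sigma_J=\prod_{k\in J}y_k^{-1}$ form a basis, which we declare orthonormal. Write $F=\sum F^\sigma\mathbf e^\sigma$.

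If $\alpha$ and $\beta$ are replaced by $1$, the difference of the two sides of (6.1) acts on $\mathbf e^\sigma$ as multiplication by $-i\sin\varphi\sum\sigma_ka_k$. Therefore
$$F^\sigma=O(d^{-1})|F|\qquad\text{for non-neutral }\sigma.\tag{6.3}$$

For large $d$, equations (2.1) and (2.4) have the form $s_kF(u^{k+})=K_k(u)F(u)$. For $k\notin J$ they give $(K_k\mathbf e^\sigma)_{J\cup k}=\mathbf e^\sigma_J$ and
$$\frac{(K_k\mathbf e^\sigma)_J}{\mathbf e^\sigma_J}=y_k+\sum_{j\in J}\frac{a_j(y_k-y_j)}{u_k-u_j}+\sum_{j\notin J\cup k}\frac{a_j(y_j^{-1}-y_k^{-1})}{u_k-u_j}+O(d^{-2}).$$
The right side equals $y_k+(y_k-y_k^{-1})h+O(d^{-2})$, where $h=\sum_{j:\,\sigma_j\ne\sigma_k}a_j/(u_k-u_j)$. Let $\sigma'$ be $\sigma$ with the $k$th sign reversed. Then
$$K_k\mathbf e^\sigma=y_k(1+h)\,\mathbf e^\sigma-y_k^{-1}h\,\mathbf e^{\sigma'}+O(d^{-2}).\tag{6.4}$$
The vectors $\sigma$ and $\sigma'$ cannot both be neutral. So for neutral $\sigma$, (6.3) and (6.4) give
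$$F^\sigma(u^{k+})=s_ky_k(1+h)F^\sigma(u)+O(d^{-2})|F(u)|.$$
The same shift multiplies $E_\sigma$ by $s_ky_k$. Since $a_kb_k=-\theta$, it multiplies $P_\sigma$ by $1+h+O(d^{-2})$.

*Step 2: the coefficients.* Let $\mathcal C_K$ be the cone where $\operatorname{Re}u_1\ge\dots\ge\operatorname{Re}u_m$ and $d\ge|u|/K$. Put $G(u)=\max|F^\sigma/P_\sigma|$, the maximum over neutral $\sigma$. By (6.3), $|F|\le C|P_\sigma|G$ for every neutral $\sigma$ and all large $u$ within a bounded distance of $\mathcal C_K$.

Choose $n_k\in b_k\mathbb Z$ with $n_1>\dots>n_m$. Let $u\in\mathcal C_K$ be large, and pass from $u+tn$ to $u+(t+1)n$, $t=0,1,\dots$, by a fixed sequence of elementary shifts and their inverses. Along this path $d\ge c(|u|+t)$, and $|E_\sigma|$ is constant. By Step 1, each shift multiplies $G$ by $1+O(d^{-2})$ and changes $F^\sigma/(E_\sigma P_\sigma)$ by $O(d^{-2})G/|E_\sigma|$. Hence the limit
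$$c_\sigma(u)=\lim_{t\to\infty}\frac{F^\sigma}{E_\sigma P_\sigma}(u+tn)$$
exists, and
$$\big|F^\sigma(u)/P_\sigma(u)-c_\sigma(u)E_\sigma(u)\big|\le C_K\,G(u)/|u|.\tag{6.5}$$
For large $t$, translation by $tn$ moves any compact set into a fixed cone. So the limit exists locally uniformly on $\mathbb C^m$. The function $c_\sigma$ is entire, and by Step 1 it is $b_k$-periodic in $u_k$.

*Step 3: the coefficients are constant.* Let $\operatorname{Re}u$ be bounded. For $t\ge t_0$, where $t_0$ is fixed, $d(u+tn)\ge ct$. By (6.4), $K_k$ is unitary up to $O(1/t)$ there, so $|F(u+tn)|\le Ct^C|F(u+t_0n)|$. For $t$ of order $|u|+t_0$, the point $u+tn$ lies in a fixed cone. Now (6.5) and (6.2) give
$$|c_\sigma(u)|\le C(1+|u|)^C\exp\Big(\sum_k(\pi+|b_k\omega_{a_k}|)\,|\operatorname{Im}u_k/b_k|\Big).$$
Since $\pi+|b_k\omega_{a_k}|<2\pi$, all nonconstant Fourier modes of $c_\sigma$ vanish.

*Step 4: conclusion.* If all $c_\sigma$ vanish, then (6.5) gives $G=0$ far out in a cone. So $F=0$ on an open set, and hence everywhere. This proves injectivity.

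On the ray $u=tv$, the function $|E_\sigma|$ with $\sigma=\operatorname{sgn}\operatorname{Im}v$ is exponentially larger than all the others, because $\omega_a<0$. So (6.5) gives $G=O(|E_\sigma|)$. The stated limit now follows from (6.3), (6.5) and the identity $F_\varnothing=\sum F^\sigma$. ∎

*Proof of Theorem 5.1 for $\theta=p/q$.* Let $l$ be good, and let $I$ index the factors of $Z_l(i)Z_l(-i)$. Put
$$F_J=\mathbb E\big[f_J/|Z_l(i)|^2\big].$$
For generic $u$, the random variable is balanced with symbol $\tilde\kappa/\kappa$, because $\delta=0$. Multiplying (5.2) by $\kappa$, we obtain, as in (2.5), the rational function
$$2\cos\varphi\,F_J+\sum_{j\notin J}\frac{a_j\beta_{jJ}F_{J\cup j}}{x-u_j}-\sum_{j\in J}\frac{a_j\alpha_{jJ}F_{J\setminus j}}{x+\varepsilon-u_j}.\tag{6.6}$$
Its value at $x=u_k-a_k$ gives (2.4). By Lemma 5.4(ii), its coefficient of $1/x$ is $-2\cos\varphi\,a(J)F_J$. As $a(I)=0$, this is (6.1). Lemma 5.2 gives (6.2). So $F$ is a bulk solution, and it remains to find its constants.

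Fix a neutral $\sigma$ and put $Q(u)=f_\varnothing(u)/(|Z_l(i)|^2E_\sigma(u))$. Since $p$ and $q$ are coprime, the indices of each sign split into groups of $p$ row indices and $q$ column indices. Define $u^*$ by placing each group at the arguments of $Z_{p+q}(\pm it)$, according to its sign. We have $x_N\in\Lambda$, so (3.4) shows that $Q(u^*)$ is an explicit nonrandom function of $t$. Because $p|\omega_1|+q|\omega_{-\theta}|=\pi q$, it has a limit $c^*_\sigma$ as $t\to\infty$. This limit depends only on $\sigma,\theta,\varphi$.

Now take $v=i\sigma+\gamma n$ with small $\gamma>0$. Integrating (5.3) horizontally and using (5.6), we get
$$\big\|\log\big(Q(tv)/Q(u^*)\big)\big\|_{L^2}\le C(\gamma+1/t).$$
Apply Proposition 6.1 with $2l$ in place of $l$ to the vector $(v_1,\bar v_1,v_2,\bar v_2,\dots)$. It shows that $\lim_t\mathbb E|Q(tv)|^2$ exists. This limit stays bounded as $\gamma\to0$, since the power factor involves only pairs from opposite half-planes.

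Convergence in probability together with this $L^2$ bound gives $\lim_{\gamma\to0}\lim_t\mathbb EQ(tv)=c^*_\sigma$. The inner limit is $c_\sigma P_\sigma(v)$, so $c_\sigma=c^*_\sigma/P_\sigma(i\sigma)$. By injectivity, $F$ depends only on $l,\theta,\varphi$. Finally, $\mathbb E\Pi_g$ is a value of $F_\varnothing$ for every $g\in\mathcal G_l(i)$. ∎

## 7. Uniqueness for irrational $\theta$

Now $\delta\ne0$, and the denominator $|Z_l(i)|^2$ has a nontrivial symbol. We move this denominator to infinity by tilting the measure. For good $l$ and $R\ge1$ put
$$U_R=\Big|\frac{Z_l(i)}{Z_l(iR)}\Big|^2,\qquad\mathbb E^Rf=\frac{\mathbb E[fU_R]}{\mathbb EU_R},\qquad\rho_R(x)=\frac{(x+\delta)^2+R^2}{x^2+R^2}.$$
The product $U_R$ is balanced. Therefore $\mathbb E^R$ satisfies (5.2) with $t=2\cos\varphi$ and $\rho=\rho_1/\rho_R$. This function $\rho$ equals $1$ at infinity. It has at most simple poles at $\pm i$ and $-\delta\pm iR$, with residues $O(|\delta|)$.

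**Lemma 7.1.** *For large good $l$ we have $\mathbb E^RM(i)^k\le C_k$ for all $k$ and all $R\ge1$. For large $R$, estimate (5.6) holds under $\mathbb E^R$ in the disc $|u-iR|\le R/2$. The constants do not depend on $l$ or $R$.*

*Proof.* Let $\eta=\operatorname{Im}u$ be large, let $|\operatorname{Re}u|\le\eta$, and suppose that the poles $\zeta$ of $\rho$ are at distance at least $\eta/4$ from $u$. By (1.4), $|y(\zeta)(u-\zeta)|^{-1}\le CM(u)$ with an absolute constant $C$. So (5.5) gives
$$\mathbb E^R[f\,w(u)]=\sum_\zeta\frac{\operatorname{Res}_\zeta\rho}{u-\zeta}\,\mathbb E^R\Big[\frac f{y(\zeta)}-\frac f{y(u)}\Big]+O(\eta^{-2})\,\mathbb E^R\big[|f|M(u)\big].$$
The sum is linear in $f$ and is at most $C|\delta|\,\mathbb E^R[|f|M(u)]$, again with an absolute constant. For small $\delta$ it can be absorbed in the proof of Lemma 5.3, for every $k$. Thus $\mathbb E^RM(u)^{2k}\le C_k$ when $\eta\ge\eta_k$. At least one of the points $i\eta_k$, $4i\eta_k$ is an allowed value of $u$. The first claim follows by (1.4).

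For large $R$, every $u$ on the circle $|u-iR|=R/2$ is allowed. Taking $f=\overline{w(u)}$ gives $\|w\|^2\le C\|w\|/R+C/R^2$ in $L^2(\mathbb E^R)$. This yields (5.6) on the circle, as before. The Poisson formula extends it to the disc. ∎

**Lemma 7.2.** *There is a sequence of good $l\to\infty$, depending only on $\theta$, such that for all $R\ge1$*
$$\Big|\partial_R\log|Z_l(iR)|-\pi q-\delta_1\arg y(iR)-\delta_2\operatorname{Im}(\log y)'(iR)\Big|\le\delta_3R^{-2}.$$
*Here $q=\#\{k\le l:a_k=-\theta\}$, and $\delta_1,\delta_2,\delta_3$ are numbers that depend only on $l$ and tend to zero.*

*Proof.* It suffices to prove this before the limit $N\to\infty$. For $-\theta\le t\le1$ put
$$D(t)=\#\{k\le l:t_k\le t\}-q(t+\theta).$$
Then $D(-\theta)=0$ and $D(0)=D(1)=\delta$. Replacing $q$ by $l/(1+\theta)=q+O(\delta)$ gives a function $D^\circ$ on the circle $\mathbb R/(1+\theta)\mathbb Z$.

The Denjoy–Koksma inequality [He] says that, when $l$ is a convergent denominator, the number of visits of $l$ consecutive orbit points to an arc differs from $l$ times its normalized length by at most $2$. So $|D^\circ|\le2$. The function $D^\circ(t+1)-D^\circ(t)$ is a step function of mean zero with just two unit jumps, at distance $|\delta|$. It therefore tends to zero in $L^1$. Any weak-$*$ limit of $D$ is thus invariant under an irrational rotation, so it is a constant. Choose a subsequence along which $D$ tends weak-$*$ to a constant $c$.

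Let $P(t)=R/(t^2+R^2)$. By the Weierstrass product,
$$\partial_R\log|Z_l(iR)|=\sum_{k\le l}\ \sum_{x\in X_{a_k}-x_N}P(x+t_k).$$
The points $x+t_k$ lie in the rod $\Delta$ attached to $x$, and their counting measure is $q\,dt+dD$, translated by $x$. Integrate by parts twice on $\Delta$, noting that the primitive of $D-c$ tends to zero uniformly. Then express the values of $P$ and $P'$ at the ends of $\Delta$ through $\int_\Delta P$ and $\int_\Delta P'$, with error $O(\max_\Delta|P''|)$. We find that the rod contributes
$$(q+o(1))\int_\Delta P+(-c+o(1))\int_\Delta P'+o(1)\max_\Delta|P''|,$$
where the first two coefficients depend only on $l$ and on the type of the rod.

Summed over all rods, the two integrals give $\pi$ and $0$. Summed over the row rods, they give $\arg y(iR)$ and $-\operatorname{Im}(\log y)'(iR)$. Finally, $\sum_\Delta\max_\Delta|P''|=O(R^{-2})$. ∎

**Lemma 7.3.** *Fix $g\in\bigcup_l\mathcal G_l(i)$ and let $f=\Pi_g$. Along the sequence of Lemma 7.2, $\sup_{R\ge1}|\mathbb E^Rf-\mathbb Ef|\to0$.*

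*Proof.* The variable $f$ is real and bounded, and its symbol $\psi$ is real on $\mathbb R$. Let $R$ be large and $|x-iR|=R/2$. Write (5.2) under $\mathbb E^R$ for $f$, and subtract $\mathbb E^Rf$ times the same identity for the constant $1$.

The poles of $\rho_1\psi$ lie in a fixed finite set. They contribute $\Phi/x+O(R^{-2})$, where $\Phi$ does not depend on $x$ and is *real* by conjugation symmetry. By Lemma 7.1, $\operatorname{Cov}^R(f,1/y)=O(1/R)$ at $x$ and at $-\delta\pm iR$. At these points $\psi-1=O(R^{-2})$. Also $\rho(x)-1=O(1/R)$. Hence
$$\operatorname{Cov}^R(f,w(x))=\Phi/x+O(R^{-2}),$$
uniformly in $l$. By the mean value property this also holds at $x=iR$. There $\Phi/x$ is purely imaginary, so $\operatorname{Cov}^R(f,\operatorname{Re}w(iR))=O(R^{-2})$.

By Lemma 7.1 and Cauchy's estimates, both $(\log y)'(iR)$ and $y(iR+\varepsilon)-y(iR)$ are $O(R^{-2})$ in $L^2(\mathbb E^R)$. Moreover,
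$$y+1/y-2\cos\varphi=2i\sin\varphi\,(\log y-i\varphi)+O\big(|y+1/y-2\cos\varphi|^2\big).$$
Taking real parts, we get $\operatorname{Cov}^R(f,\arg y(iR))=O(R^{-2})$. Lemma 7.2 now gives
$$|\partial_R\mathbb E^Rf|=2\big|\operatorname{Cov}^R\big(f,\partial_R\log|Z_l(iR)|\big)\big|\le C_g(|\delta_1|+|\delta_2|+\delta_3)R^{-2}.$$
For bounded $R$ the same bound follows directly from Lemma 7.2 and (1.4). Since $\mathbb E^1=\mathbb E$, integration in $R$ completes the proof. ∎

*Proof of Theorem 5.1 for irrational $\theta$.* Fix a large $l$ from Lemma 7.2, and let $I$ index the factors of $Z_l(i)Z_l(-i)$. Then $a(I)=2\delta$. Put
$$F^R_J=\mathbb E^R\big[f_J/|Z_l(i)|^2\big].$$
By Lemmas 5.2 and 7.1, these entire functions satisfy (6.2) uniformly in $R$. Let $F$ be a limit point as $R\to\infty$.

Apply (5.2) under $\mathbb E$ to the balanced product $f_J/|Z_l(iR)|^2$, whose symbol is $\tilde\kappa/(\kappa\rho_R)$. Multiply by $\kappa/\mathbb EU_R$. The result is (6.6) for $F^R$, with two changes:

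- The residue at $u_j$ is divided by $\rho_R(u_j)$, which tends to $1$.
- There are two extra simple poles, at $-\delta\pm iR$. By Lemma 7.1 their residues tend to $-\delta e^{\mp i\varphi}F_J$.

At $x=u_k-a_k$ the extra poles contribute $o(1)$, so $F$ satisfies (2.4). In the limit they add $-a(I)\cos\varphi\,F_J$ to the coefficient of $1/x$, so Lemma 5.4(ii) gives (6.1). Thus $F$ is a bulk solution.

As $\theta$ is irrational, $\sigma$ is neutral only if half of the indices of each type have $\sigma_k=1$. So any two neutral sign vectors differ by a type-preserving permutation. The function $F_\varnothing$ is invariant under such permutations. Apply Proposition 6.1 to a purely imaginary $v$ with distinct nonzero coordinates and neutral signs, and to its type-preserving permutations. This expresses all $c_\sigma$ as explicit multiples of one of them. Hence $F$ is determined up to a scalar.

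The scalar is fixed by the fact that $F_\varnothing=1$ at the arguments of $Z_l(i)Z_l(-i)$. So $F$ depends only on $l,\theta,\varphi$. In particular, for $g\in\mathcal G_l(i)$ the limit $\lim_R\mathbb E^R\Pi_g$ exists and depends only on $g,l,\theta,\varphi$. By Lemma 7.3,
$$\mathbb E\Pi_g=\lim_{l\to\infty}\lim_{R\to\infty}\mathbb E^R\Pi_g,$$
which depends only on $g,\theta,\varphi$. ∎

**Corollary 7.4.** *Theorem 5.1 also holds for the Jack–Plancherel measure on partitions of $n$, with $L=\sqrt{\theta n}$ and $x_N/L\to2\cos\varphi$.*

*Proof.* Take $\tau=\theta n$, so that $\langle1\rangle_n=\langle1\rangle_{n-1}$. Proposition 1.2 gives (5.2), with the terms containing $f/y$ averaged over partitions of $n-1$ and the others over partitions of $n$. By (1.5), these two measures are coupled by adding a box of content $c$ with probability $\operatorname{Res}_c1/Y$. This multiplies a balanced product by $\psi(c-x_N)$.

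For the monomials in (5.5) that factor is $1+O(\eta^{-2})$, so Lemma 5.3 still holds. It follows that, for each $K$,
$$\operatorname{Prob}\{|c-x_N|\le K\}\le(1+K^2)\,\mathbb E|Y(x_N+i)|^{-1}=O(1/L).$$
So the bounded factors $\psi(c-x_N)$ tend to $1$ in probability. The two measures therefore have the same limiting averages, and these satisfy (5.2) with $\rho=1$, $t=2\cos\varphi$. The rest of the proof is unchanged. ∎

**Remark 7.5.** 1. Since $x_N$ may be shifted, the limit process is invariant under translations by $\Lambda$ for rational $\theta$, and under all translations for irrational $\theta$. By (5.6), the row rods cover a fraction $\varphi/\pi$ of the line, so the density is $\varphi/(\pi\theta)$.

2. For $\theta=1$, the limits in Theorems 4.1 and 5.1 are, up to a shift by $\frac12$, the gamma kernel process [BO3] and the discrete sine process [BOO].
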